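\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Pol}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal approximants and the Nyman--Beurling distance]{Optimal approximants of Dirichlet series and the Nyman--Beurling distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cyclicity, optimal approximation, Dirichlet series, Riemann hypothesis.}
\subjclass[2020]{Primary: 11M26. Secondary: 30B50, 30E10, 47A16.}

\begin{abstract}
For a Dirichlet series $F$ that continues across the critical line and has no zeros to the right of it, we study the least value $d_N(F)$ of $\|1-FA\|$ among Dirichlet polynomials $A$ of length $N$. We prove that $d_N(F)^2\log N$ converges to $\sum m(\rho)^2/|\rho|^2$, where $\rho$ runs over the distinct zeros on the line and $m(\rho)$ is the multiplicity. For $F=\zeta$ this establishes the conjectured asymptotic formula for the distance in the Nyman--Beurling--B\'aez-Duarte criterion, assuming only the Riemann hypothesis. The formula is therefore equivalent to that hypothesis. We also give an unconditional two-term formula for the continuous version of the distance.
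\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cyclicity and the Riemann hypothesis}
This paper concerns a quantitative cyclicity problem for Dirichlet series, modeled on one for the unit disk. The Dirichlet-type space $D_\alpha$ consists of the power series $\sum a_k\omega^k$ with $\sum(k+1)^\alpha|a_k|^2<\infty$. A function $f\in D_\alpha$ is \emph{cyclic} if $p_nf\to1$ in norm for some polynomials $p_n$. In the Hardy space $H^2=D_0$ the cyclic functions are the outer functions, by Beurling's theorem. In the Dirichlet space $D_1$, the description proposed by Brown and Shields has recently been disproved \cite{CFG26}.

B\'en\'eteau, Condori, Liaw, Seco and Sola \cite{BCLSS15} measured cyclicity by the distance from $1$ to the products $pf$ with $\deg p\le n$, and called the minimizers \emph{optimal approximants}; see \cite{BC21} for a survey. Suppose that $f$ is analytic across the unit circle, has no zeros inside it, and has at least one zero on it. They proved that the square of the distance is then comparable to $n^{\alpha-1}$ for $\alpha<1$, and to $1/\log n$ for $\alpha=1$. In $H^2$, a boundary zero of multiplicity $m$ contributes $m^2/n$, as was already known in prediction theory (see \cite{GR54} and \cite{Bur02}).

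A problem of the same kind, with infinitely many boundary zeros, arises from the Riemann zeta function. On the critical line $s=\frac12+it$, put
\[
\|\Phi\|^2=\int_\RR|\Phi(\tfrac12+it)|^2\,d\nu(t),\qquad d\nu(t)=\frac{dt}{2\pi(\frac14+t^2)} .
\]
The map $\omega=1-1/s$ takes the half-plane $\re s>\frac12$ onto the disk, and it takes $\nu$ to normalized arc length. Let $\Pol_N$ be the space of Dirichlet polynomials $\sum_{n\le N}a_nn^{-s}$, and let
\[
d_N=\inf_{A\in\Pol_N}\|1-\zeta A\|.
\]
Strengthening a criterion of Nyman \cite{Nym50} and Beurling \cite{Beu55}, B\'aez-Duarte \cite{BD03} proved that the Riemann hypothesis (RH) holds if and only if $d_N\to0$.

B\'aez-Duarte, Balazard, Landreau and Saias \cite{BBLS00} showed that $d_N^2\gg1/\log N$. They conjectured that $d_N^2\log N$ tends to $2+\gamma_0-\log4\pi$, where $\gamma_0$ is Euler's constant. Burnol \cite{Bur02} improved their lower bound to
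\begin{equation}\label{burnol}
\liminf_{N\to\infty}d_N^2\log N\ge\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}.
\end{equation}
Here and below, a starred sum runs over the \emph{distinct zeros on the critical line}, and $m(\rho)$ is the multiplicity. With multiple zeros allowed for, the conjecture reads (see \cite{BCF13})
\begin{equation}\label{conj}
d_N^2\sim\frac1{\log N}\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}.
\end{equation}

Since \eqref{conj} implies RH, the question is whether it follows from RH. The best upper bound under RH that we know of is due to Balazard and de Roton \cite{BR10}:
\[
d_N^2\ll_\eps(\log\log N)^{5/2+\eps}(\log N)^{-1/2}.
\]
Bettin, Conrey and Farmer \cite{BCF13} proved \eqref{conj} assuming both RH and
\begin{equation}\label{bcf}
\sum_{|\operatorname{Im}\rho|\le T}|\zeta'(\rho)|^{-2}\ll T^{3/2-\delta}\quad\text{for some }\delta>0.
\end{equation}
This extra hypothesis forces all zeros to be simple, and it is not known to follow from RH.

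\subsection{Plan of the paper}
Our main result, Theorem \ref{t-zeta}, is that RH alone implies \eqref{conj}. It is a special case of a theorem about general Dirichlet series, so we make the following definition.

\begin{defn}
Let $0<\|F\|<\infty$. The \emph{optimal approximant} of length $N$ to $1/F$ is the element of $\Pol_N$ that minimizes $\|1-FA\|$. The minimum is the \emph{optimal norm} $d_N(F)$.
\end{defn}

The usual candidates for good approximants are means of the series for $1/F$. In the disk, \cite{BCLSS15} uses weighted means of the Taylor series of $1/f$. Their counterpart for $\zeta$ is the polynomial
\begin{equation}\label{VN}
V_N(s)=\sum_{n\le N}\Big(1-\frac{\log n}{\log N}\Big)\frac{\mu(n)}{n^s}
\end{equation}
used in \cite{BCF13}. The error made by such means involves the residues of $1/F$, which is the source of \eqref{bcf}.

In Section \ref{s-construction} we choose the error first and the polynomial afterwards. We build a function $H$ that vanishes at the zeros of $F$ and is close to $1$ elsewhere on the line. Then $H/F$ is analytic across the line, so its Fourier transform is negligible beyond $\log N$. We keep the coefficients of $1/F$ only up to a power of $\log N$, and obtain the others by sampling this Fourier transform. The function $H$ is a product over the zeros, in the spirit of the way \cite{BCLSS15} treats multiple zeros by multiplying approximants. This makes our estimates independent of how close the zeros are to one another.

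In Section \ref{s-rate} we adapt Burnol's lower bound and obtain the limit of $d_N(F)^2\log N$ in Theorem \ref{t-main}. That theorem applies to every $L$-function in the Selberg class that satisfies its Riemann hypothesis. In Section \ref{s-off} we drop RH, and prove an unconditional formula for the continuous version of the distance. Section \ref{s-error} describes where the error of the optimal approximants is located, and lists some open questions.

Throughout, we write
\[
s=\sigma+it,\qquad z=s-\tfrac12=x+it,\qquad\tau=|t|+2,
\]
and zeros are written $\rho=\beta+i\gamma$. The positive constants $C$ and $c$ may change from line to line.

\section{Construction of the approximants}\label{s-construction}

\subsection{Admissible functions}

\begin{defn}
A function $F$ is \emph{admissible} if there are $h\in(0,\frac1{10})$, $K\ge0$ and $\sigma_0\ge2$ such that
\begin{itemize}
\item[(A1)] $F$ is meromorphic for $x>-5h$, with no pole except possibly at $s=1$, and $F(s)\ll|s|^K$ there for $|s-1|\ge\frac14$;
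\item[(A2)] $\inf_{\sigma\ge\sigma_0}|F(s)|>0$;
\item[(A3)] $F$ has no zeros with $x>0$.
\end{itemize}
If, in addition, $F=\sum f_nn^{-s}$ converges absolutely in some half-plane, we call $F$ an \emph{admissible Dirichlet series}.
\end{defn}

For a Dirichlet series, (A2) just says that $f_1\neq0$. In that case we enlarge $\sigma_0$ so that $\sum_{n\ge2}|f_n|n^{-\sigma_0}\le|f_1|/2$. Then $1/F$ is also a Dirichlet series, absolutely convergent for $\sigma\ge\sigma_0$. The zeta function and the other members of the Selberg class satisfy (A1) and (A2), and for them (A3) is the Riemann hypothesis.

Let $\ZZ$ be the family of zeros of $F$ with $\beta\ge\frac12-2h$, repeated according to multiplicity. The following estimates are classical for $\zeta$ (see \cite[Chapters 9 and 14]{Tit86}), and the usual proofs apply.

\begin{lem}\label{l-standard}
Let $F$ be admissible and $\vartheta>0$.
\begin{itemize}
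\item[(i)] At most $C_0\log\tau$ members of $\ZZ$ satisfy $|\gamma-t|\le1$, where $C_0=C_0(F)$.
\item[(ii)] For $|x|\le h$,
\[
|F(s)|^{-1}\ll\tau^C\prod_{\rho\in\ZZ,\ |\gamma-t|\le1}|s-\rho|^{-1}.
\]
\item[(iii)] For $x\ge\vartheta$, we have $1/F\ll_\vartheta\tau^{C(\vartheta)}$.
\item[(iv)] If $F$ is a Dirichlet series, then $1/F\ll_\vartheta\tau^\vartheta$ for $x\ge\vartheta$, and $F\ll_\vartheta\tau^\vartheta$ for $x=0$.
\end{itemize}
\end{lem}

\begin{proof}
By compactness and (A2), we may assume that $|t|$ is large. Let $\Delta_j$ be the closed disk with center $\sigma_0+it$ and radius $\sigma_0-\frac12+jh$. Jensen's formula on $\Delta_4$ shows that $\Delta_3$ contains $O(\log\tau)$ zeros. A bounded number of such disks cover the zeros in (i), so (i) follows.

Divide $F$ by $\prod_{\rho\in\Delta_3}(s-\rho)$. The quotient has no zeros in $\Delta_3$. Its modulus is at most $\tau^C$ on $\Delta_4$ and at least $\tau^{-C}$ at the center. The Borel--Carath\'eodory inequality gives
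\[
\log|F(s)|=\sum_{\rho\in\Delta_3}\log|s-\rho|+O(\log\tau),\qquad s\in\Delta_2.
\]
The zeros that occur in only one of this sum and the product in (ii) number $O(\log\tau)$, and their distances from $s$ lie between two positive constants. This proves (ii).

By (A3), the same inequality applies to $\log F$ on disks contained in $x>0$. It gives $\log|F|=O_\vartheta(\log\tau)$ for $\frac12+\vartheta\le\sigma\le\sigma_0$, and hence (iii).

For a Dirichlet series, $\log F$ is bounded for $\sigma\ge\sigma_0$. Hadamard's three circles theorem, with center $\sigma_0+1+it$, then improves the last bound to $O_\vartheta((\log\tau)^{1-c(\vartheta)})$. Thus $F^{\pm1}\ll_\vartheta\tau^\vartheta$ for $x\ge\vartheta$ and large $|t|$. The Phragm\'en--Lindel\"of principle on $-h\le x\le\vartheta$, with $\vartheta$ small, gives the bound on $x=0$.
\end{proof}

By (i), the series
\[
\Sigma_F(\varphi)=\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}\,\varphi(\gamma)
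\]
converges for every bounded function $\varphi$ on $\RR$. We identify functions on the critical line with functions of $t$.

\subsection{The model of a single zero}\label{s-model}
For an interval $I\subset[0,1]$, let $P_{m,I}$ be the polynomial of degree less than $m$ such that $\int_IP_{m,I}\,q\,du=q(0)$ whenever $\deg q<m$. Write $\|P_{m,I}\|_I$ for its norm in $L^2(I)$. Expanding in Legendre polynomials gives
\begin{equation}\label{legendre}
\|P_{m,[0,1]}\|_{[0,1]}^2=P_{m,[0,1]}(0)=\sum_{j<m}(2j+1)=m^2 .
\end{equation}
By scaling, $\|P_{m,I}\|_I^2=m^2/(1-\eps)$ for $I=[0,1-\eps]$. The norm depends continuously on the endpoints of $I$, and it does not decrease when $I$ shrinks.

The Laplace transform $\kappa_{m,I}(w)=\int_IP_{m,I}(u)e^{-uw}\,du$ satisfies
\begin{equation}\label{model}
\kappa_{m,I}(w)=1+O(w^m)\quad(w\to0),\qquad
\frac1{2\pi}\int_\RR|\kappa_{m,I}(iy)|^2dy=\|P_{m,I}\|_I^2,
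\end{equation}
and $\kappa_{m,I}(w)\ll(1+|w|)^{-1}$ for $\re w\ge0$. Near a zero $\rho$ of multiplicity $m$, the error of our approximant will look like $\kappa_{m,I}(L(s-\rho))$ with $L=\log N$.

\subsection{Approximants with a prescribed error}
The next lemma treats all the zeros at once. In the rest of this section, constants may depend on $F$, $\eps$ and the function $G$ below. They do not depend on $L$, $t$ or $u$ unless this is indicated.

\begin{lem}[Vanishing Lemma]\label{l-vanishing}
Let $F$ be admissible. There are positive constants $a\le\min(h,\frac1{16})$ and $C_F$, depending only on $F$, with the following property. For every $\eps\in(0,\frac14)$ there are functions $H=H_L$, defined for all large $L$ and analytic in the strip $|x|\le a$, such that
\begin{itemize}
\item[(H1)] $H/F$ is analytic in the strip, and $H/F\ll_L\tau^{C\sqrt L}$ there; moreover
\[
H/F\ll e^{(1-\eps/2)aL}\,\tau^{C\sqrt L}\qquad\text{on }x=-a;
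\]
\item[(H2)] $H-1\ll e^{-c\sqrt L}\,\tau$ on $x=a$;
\item[(H3)] $H\ll\tau^{1/16}$ on $x=0$;
\item[(H4)] for every continuous $\varphi\colon\RR\to[0,1]$,
\[
\limsup_{L\to\infty}\Big|L\int\varphi\,|1-H|^2\,d\nu-\Sigma_F(\varphi)\Big|\le C_F\,\eps .
\]
\end{itemize}
\end{lem}

We first show how the lemma produces Dirichlet polynomials, and prove it afterwards.

\begin{prop}\label{p-construction}
Let $F$ be an admissible Dirichlet series and $G$ a Dirichlet polynomial. Fix $\eps$, and let $H=H_L$ be as in the Vanishing Lemma, with $L=\log N$. Then there are $A\in\Pol_N$ such that
\[
\|(G-FA)-G(1-H)\|=o(L^{-1/2})\qquad\text{as }N\to\infty.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the first coefficients.}
Put $Y=\lceil L^{80}\rceil$ and $X=Y^2$. Write $G/F=\sum b_nn^{-s}$, so that $\sum|b_n|n^{-\sigma_0}<\infty$. Fix a smooth function $\psi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and let
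\[
M(s)=\sum_nb_n\,\psi(n/X)\,n^{-s}.
\]
The Mellin transform $\widetilde\psi(v)$ is analytic for $\re v>0$ and decays rapidly on vertical lines. By Mellin inversion and Lemma \ref{l-standard}(iv), for $x\ge0$ and $\vartheta>0$,
\[
M(s)=\frac1{2\pi i}\int_{\re v=\vartheta}\frac{G(s+v)}{F(s+v)}\,\widetilde\psi(v)X^v\,dv\ll_\vartheta(X\tau)^\vartheta .
\]
In particular,
\begin{equation}\label{Mbound}
M(s)\ll(L\tau)^{1/40}\qquad\text{for }x\ge0.
\end{equation}
We also have the trivial bound $M(s)\ll X^{\sigma_0}$ for $\sigma\ge0$.

\emph{Step 2: the Fourier transform of the remainder.}
Let
\[
\Psi(s)=\exp\Big(\frac{z^2}{L^8}-\frac z{L^2}\Big),\qquad R=\Psi\cdot\Big(\frac{GH}F-M\Big).
\]
In any fixed vertical strip, $\Psi\ll e^{-t^2/L^8}$. By (H1), $R$ is analytic and rapidly decreasing in $|x|\le a$. Hence
\[
g(u)=\frac1{2\pi}\int_\RR R(\tfrac12+x+it)\,e^{u(x+it)}\,dt
\]
does not depend on $x\in[-a,a]$. It is integrable, and $R(\frac12+it)=\int_\RR g(u)e^{-itu}du$.

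Take $x=-a$. Since $\int e^{-t^2/L^8}\tau^{C\sqrt L}dt=e^{o(L)}$, property (H1) gives
\begin{equation}\label{gright}
\int_L^\infty|g(u)|\,du\ll e^{-aL}\big(e^{(1-\eps/2)aL}+X^{\sigma_0}\big)e^{o(L)}\ll e^{-\eps aL/3}.
\end{equation}

Next take $x=a$. There $GH/F\ll\tau^2$ by (H2) and Lemma \ref{l-standard}(iv). Together with \eqref{Mbound}, this gives
\begin{equation}\label{gall}
g(u)\ll L^{12}e^{au}.
\end{equation}

For small $u$ we need a better bound. On $x=a$, write
\[
R=\Psi\,G\,\frac{H-1}F+\Psi\cdot\Big(\frac GF-M\Big).
\]
By (H2), the first term contributes $O(L^{12}e^{-c\sqrt L}e^{au})$ to $g(u)$. The second term is analytic for $x>0$, and we move its line of integration to $x_1=2\sigma_0+1$. On that line $G/F-M\ll X^{\sigma_0-x_1}$, so the contribution is $O(L^4X^{\sigma_0-x_1}e^{x_1u})$. Therefore
\begin{equation}\label{gleft}
\int_{-\infty}^{\log Y}|g(u)|\,du\ll L^{12}Y^ae^{-c\sqrt L}+L^4Y^{-1}\ll L^{-1}.
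\end{equation}

\emph{Step 3: sampling.}
Define
\[
M_1(s)=\sum_{Y<n\le N}\Big(\sqrt n\int_{\log(n-1)}^{\log n}g(u)\,du\Big)n^{-s},\qquad A=M+M_1 .
\]
For large $N$ we have $A\in\Pol_N$. If $\log(n-1)\le u\le\log n$, then
\[
|e^{-itu}-n^{-it}|\le\min(2,2|t|e^{-u})\le2\tau^{1/4}e^{-u/4}.
\]
By \eqref{gright}, \eqref{gall}, \eqref{gleft} and the inequality $a\le\frac1{16}$, on the critical line we have
\[
R-M_1\ll L^{-1}+\tau^{1/4}L^{12}\int_{\log Y}^\infty e^{-3u/16}du\ll\tau^{1/4}L^{-1}.
\]
Lemma \ref{l-standard}(iv) shows that $\|F\tau^{1/4}\|<\infty$. Hence $\|F(R-M_1)\|\ll L^{-1}$.

\emph{Step 4: the error.}
Since $FR=\Psi(GH-FM)$,
\begin{equation}\label{identity}
G-FA=G(1-H)+(1-\Psi)(GH-FM)+F(R-M_1).
\end{equation}
On the critical line, $1-\Psi\ll\min(1,|t|/L^2)$. Also $GH-FM\ll L^{1/40}\tau^{1/16}$, by (H3), \eqref{Mbound} and Lemma \ref{l-standard}(iv). Thus
\begin{equation}\label{cutoff}
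\|(1-\Psi)(GH-FM)\|^2\ll L^{1/20}\int_\RR\min\Big(1,\frac{t^2}{L^4}\Big)\tau^{-15/8}dt\ll L^{1/20-7/4}.
\end{equation}
The last two terms of \eqref{identity} therefore have norm $o(L^{-1/2})$.
\end{proof}

It remains to construct $H$.

\begin{proof}[Proof of the Vanishing Lemma]
We split the zeros at a height $Q\ge2$ that depends on $\eps$ but not on $L$. The finitely many low zeros are treated with the model of Section \ref{s-model}. Each high zero receives a cruder factor, whose modulus on the critical line exceeds $1$ only slightly.

\emph{Step 1: an auxiliary function.}
For $\Lambda\ge4$, let $P$ be the restriction of $e^{-u}$ to $[1/\Lambda,\Lambda]$, normalized to have integral $1$ and extended by zero. Let $\eta$ be the distance from $P$ to $e^{-u}$ in $L^1(0,\infty)$. Since $\eta\to0$ as $\Lambda\to\infty$, we can fix $\Lambda$ so that $(1+\eta)^{C_0}\le e^{1/20}$.

Put $\kappa(w)=\int P(u)e^{-uw}du$. Then $\kappa(0)=1$, and $|\kappa(w)|\le e^{\Lambda|\re w|}$ when $\re w\le0$. When $\re w\ge0$,
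\begin{equation}\label{kappa}
|\kappa(w)|\le e^{-\re w/\Lambda},\qquad\kappa(w)\ll\frac1{1+|w|},\qquad
|1-\kappa(w)|\le\Big|\frac w{1+w}\Big|+\eta\le1+\eta .
\end{equation}
Fix a positive $a\le\min(h,1/(4\Lambda))$ such that $F$ has no zero on $x=-a$.

\emph{Step 2: the high zeros.}
In this step all constants depend only on $F$, and sums and products run over $\rho\in\ZZ$ with $|\gamma|>Q$. For such a zero, put $\delta=\frac12-\beta\in[0,2h]$ and
\[
\ell=\ell_\rho=\frac L{|\gamma|^{1/2}}+\sqrt L,\qquad
e_\rho(s)=\kappa\big(\ell(s-\rho)\big)\exp\big(\ell((z-i\gamma)^2-\delta^2)\big).
\]
Then $e_\rho(\rho)=1$. We have $\re(s-\rho)=x+\delta$, and the exponential factor has modulus $\exp(\ell(x^2-(t-\gamma)^2-\delta^2))$. Since $\Lambda a+a^2\le\frac12$ and $a/\Lambda\ge4a^2$, it follows that
\begin{align}
|e_\rho(s)|&\le e^{-\sqrt L(t-\gamma)^2/2}&&(|x|\le a,\ |t-\gamma|\ge1),\label{far}\\
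|e_\rho(s)|&\le e^{-3a^2\sqrt L-(t-\gamma)^2}&&(x=a).\label{right}
\end{align}
On $x=0$ the exponential factor is a real number in $(0,1]$. So $1-e_\rho$ is a convex combination of $1$ and $1-\kappa(\ell(s-\rho))$, and \eqref{kappa} gives
\begin{equation}\label{line}
|1-e_\rho(s)|\le1+\eta,\qquad e_\rho(s)\ll\frac{e^{-\sqrt L(t-\gamma)^2}}{1+\ell|t-\gamma|}\qquad(x=0).
\end{equation}
Finally, the maximum principle on the disk $|s-\rho|\le2$ gives
\begin{equation}\label{near}
\Big|\frac{1-e_\rho(s)}{s-\rho}\Big|\le e^{(2\Lambda+9)\ell}\qquad(|x|\le a,\ |t-\gamma|\le1).
\end{equation}

Let $H_1=\prod(1-e_\rho)$. By Lemma \ref{l-standard}(i),
\begin{equation}\label{gauss}
\sum e^{-(t-\gamma)^2/2}\ll\log\tau .
\end{equation}
Together with \eqref{far}, this shows that the product converges locally uniformly in the strip. It also shows that, for large $L$,
\begin{equation}\label{farprod}
\prod_{|\gamma-t|>1}(1+|e_\rho(s)|)\le\exp\big(Ce^{-\sqrt L/2}\log\tau\big)\le\tau^{1/80}\qquad(|x|\le a).
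\end{equation}
By \eqref{line} and \eqref{farprod}, on $x=0$ every subproduct of $H_1$ has modulus at most $(1+\eta)^{C_0\log\tau}\tau^{1/80}\le\tau^{1/16}$. Telescoping the product, we get
\begin{equation}\label{H1line}
|H_1|\le\tau^{1/16},\qquad|1-H_1|\le\tau^{1/16}\sum|e_\rho|\qquad(x=0).
\end{equation}
Now apply the Cauchy--Schwarz inequality to the last sum, and use \eqref{line} and \eqref{gauss}:
\begin{align*}
\|1-H_1\|^2&\ll\sum\int_\RR\frac{\tau^{-15/8}\log\tau\;e^{-(t-\gamma)^2}}{(1+\ell_\rho|t-\gamma|)^2}\,dt\\
&\ll\sum\frac{|\gamma|^{-7/4}}{\ell_\rho}\le\frac1L\sum|\gamma|^{-5/4}.
\end{align*}
The last series is a tail of a convergent series. Lemma \ref{l-standard}(i) also gives
\[
\sum_{|\gamma-t|\le1}\ell_\rho\ll LQ^{-1/3}+\sqrt L\log\tau .
\]
We can therefore fix $Q$ so large that, for all large $L$,
\begin{equation}\label{Qchoice}
L\|1-H_1\|^2\le\eps^2,\qquad
\prod_{|\gamma-t|\le1}e^{(2\Lambda+9)\ell_\rho}\le e^{\eps aL/2}\,\tau^{C\sqrt L}.
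\end{equation}
We also require that the terms with $|\gamma|>Q$ contribute at most $\eps$ to $\Sigma_F(1)$.

\emph{Step 3: the low zeros.}
Let $\ZZ_0$ be the finite set of distinct $\rho\in\ZZ$ with $|\gamma|\le Q$. By Section \ref{s-model}, there is $\eps'>0$ such that the interval $I=[\eps',1-\eps]$ satisfies
\begin{equation}\label{Ichoice}
m(\rho)^2\le\|P_{m(\rho),I}\|_I^2\le\frac{m(\rho)^2}{1-2\eps}\qquad(\rho\in\ZZ_0).
\end{equation}
By Hermite interpolation, there are polynomials $q_\rho$ in $1/s$, independent of $L$, with the following properties: $q_\rho-1$ vanishes to order at least $m(\rho)$ at $\rho$, and $q_\rho$ vanishes to order at least $m(\rho')$ at every other $\rho'\in\ZZ_0$. They are bounded in the strip. Put
\[
E(s)=\sum_{\rho\in\ZZ_0}q_\rho(s)\,\kappa_{m(\rho),I}\big(L(s-\rho)\big),\qquad H=(1-E)H_1 .
\]
By \eqref{model}, $1-E$ vanishes to order at least $m(\rho)$ at each $\rho\in\ZZ_0$. For fixed $L$, the function $E$ is bounded in the strip. From the position of $I$ we obtain
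\begin{equation}\label{Ebounds}
E\ll e^{(1-\eps)aL}\quad(x=-a),\qquad E\ll e^{-\eps'aL}\quad(x=a).
\end{equation}

On $x=0$, the term of $E$ belonging to $\rho$ is $O((1+L|t-\gamma|)^{-1})$. It is exponentially small if $\beta<\frac12$. The product of two terms with different ordinates has integral $O(L^{-2}\log L)$. So \eqref{model} and the substitution $y=L(t-\gamma)$ give, for bounded continuous $\varphi$,
\begin{equation}\label{Elimit}
\lim_{L\to\infty}L\int\varphi\,|E|^2d\nu=\sideset{}{^*}\sum_{|\gamma|\le Q}\frac{\|P_{m(\rho),I}\|_I^2}{|\rho|^2}\,\varphi(\gamma).
\end{equation}

\emph{Step 4: verification of} (H1)--(H4).
Every zero of $F$ in the strip belongs to $\ZZ$ and is cancelled by $H$. Thus $H/F$ is analytic there. By Lemma \ref{l-standard}(ii), \eqref{near}, \eqref{farprod} and \eqref{Qchoice},
\[
\frac{H(s)}{F(s)}\ll e^{\eps aL/2}\,\tau^{C\sqrt L}\;|1-E(s)|\prod_{\rho\in\ZZ_0,\ |\gamma-t|\le1}|s-\rho|^{-m(\rho)} .
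\]
For fixed $L$, the part of this expression starting with $|1-E(s)|$ is bounded in the strip. On $x=-a$ it is $O(e^{(1-\eps)aL})$, by \eqref{Ebounds} and because $\ZZ_0$ has positive distance from that line. This proves (H1).

On $x=a$, the sum $S=\sum|e_\rho|$ is $O(e^{-3a^2\sqrt L}\log\tau)$, by \eqref{right} and \eqref{gauss}. For large $L$ it follows that $|H_1-1|\le Se^S\ll e^{-3a^2\sqrt L}\tau$. With \eqref{Ebounds}, this proves (H2). Property (H3) follows from \eqref{H1line}, since $E$ is bounded on $x=0$ uniformly in $L$.

For (H4), write
\[
1-H=E+(1-H_1)-E(1-H_1).
\]
Choose a compact neighborhood of the ordinates of $\ZZ_0$ that contains no ordinate of a high zero. On it, $1-H_1\to0$ uniformly, by \eqref{line} and \eqref{H1line}. Outside it, $E\ll1/L$. Both $\|E\|$ and $\|1-H_1\|$ are $O(L^{-1/2})$, so $\|E(1-H_1)\|=o(L^{-1/2})$. By \eqref{Qchoice},
\[
\limsup_{L\to\infty}\sqrt L\,\|(1-H)-E\|\le\eps .
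\]
By \eqref{Ichoice} and the choice of $Q$, the limit in \eqref{Elimit} differs from $\Sigma_F(\varphi)$ by at most $(4\Sigma_F(1)+1)\eps$ when $0\le\varphi\le1$. Now (H4) follows from the triangle inequality in $L^2(\varphi\,d\nu)$.
\end{proof}

\section{Asymptotics of the optimal norms}\label{s-rate}

We begin with the lower bound, which holds for a larger class of approximants. Let $\EE_L$ be the space of functions
\[
A(s)=\int_{[0,L]}e^{-uz}\,d\lambda(u),
\]
where $\lambda$ is a finite complex measure. Note that $\Pol_N\subset\EE_{\log N}$. Distances are taken in the norm $\|\cdot\|$.

For $F=\zeta$ and $G=1$, the next lemma is Burnol's theorem \cite{Bur02}; see \cite{Rot06} for the Selberg class. The proof is a version of his duality argument.

\begin{lem}\label{l-lower}
Let $F$ be admissible with $\|F\|<\infty$, and let $G$ be bounded and analytic for $x>-5h$. Then
\[
\liminf_{L\to\infty}L\,\dist^2(G,F\cdot\EE_L)\ge\Sigma_F(|G|^2).
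\]
\end{lem}

\begin{proof}
Let $\rho$ be a zero of multiplicity $m$ on the critical line, and let $P=P_{m,[0,1]}$. Integration by parts gives
\[
\Theta(w):=\int_0^1P(u)e^{uw}du=e^wk_1(w)-k_0(w),
\]
where
\[
k_j(w)=\sum_{r<m}(-1)^rP^{(r)}(j)\,w^{-r-1},\qquad j=0,1.
\]
Put $F^\#(s)=\overline{F(1-\bar s)}$. The quotient $F^\#/F$ is analytic and unimodular on the critical line. By Hermite interpolation, choose a polynomial $W$ in $1/s$ and a polynomial $W_1$ in $1/(1-s)$ such that
\begin{itemize}
\item both are $O(|s|^{-K-2})$ at infinity;
\item $FW$ is analytic at $s=1$, and $F^\#W_1$ is analytic at $s=0$;
\item $W$ and $V:=W_1F^\#/F$ are both $1+O((s-\rho)^m)$ at $\rho$.
\end{itemize}
Define
\[
\Phi_\rho(s)=L\,e^{L(s-\rho)}k_1(L(s-\rho))\,V(s)-L\,k_0(L(s-\rho))\,W(s).
\]
By the third condition, $\Phi_\rho$ is analytic at $\rho$. On the critical line, uniformly in $L\ge1$,
\begin{equation}\label{Phi}
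\Phi_\rho(\tfrac12+it)=L\,\Theta(iL(t-\gamma))\,\mathbf 1_{\{|t-\gamma|\le1\}}+O(\tau^{-2}).
\end{equation}

We claim that
\begin{equation}\label{dual}
\int_\RR FA\,\Phi_\rho\,dt=0\quad(A\in\EE_L),\qquad
\lim_{L\to\infty}\frac1{2\pi}\int_\RR G\,\Phi_\rho\,dt=m^2G(\rho).
\end{equation}
For the first assertion, write $FA\Phi_\rho$ as
\[
L\,e^{L(s-\rho)}A\cdot k_1F^\#W_1-L\,A\cdot k_0FW .
\]
Both $F$ and $F^\#$ vanish to order $m$ at $\rho$. So the first term is analytic for $x\le0$, and the second for $x\ge0$. Each is $O(|s|^{-2})$ in its half-plane, and so each has integral zero.

For the second assertion, indent the line by a small fixed semicircle to the left of $\rho$. On the new contour,
\[
Lk_j(L(s-\rho))=\frac{P(j)}{s-\rho}+O(1/L).
\]
The integral of the term containing $e^{L(s-\rho)}$ tends to zero. This follows from the Riemann--Lebesgue lemma on the vertical parts and from dominated convergence on the semicircle. For the other term, we close the contour to the right and obtain $P(0)G(\rho)+o(1)$. By \eqref{legendre}, $P(0)=m^2$, which proves \eqref{dual}.

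Now take a finite set of distinct zeros on the line, and sum over this set to define
\[
\Phi=\sum\frac{\overline{G(\rho)}}{|\rho|^2}\,\Phi_\rho,\qquad S=\sum\frac{m(\rho)^2|G(\rho)|^2}{|\rho|^2}.
\]
We may assume that $S>0$. By \eqref{dual}, $\frac1{2\pi}\int(G-FA)\Phi\,dt=S+o(1)$, and this integral does not depend on $A\in\EE_L$. By \eqref{Phi}, \eqref{legendre} and Plancherel's theorem,
\[
\frac1{2\pi}\int_\RR|\Phi|^2|s|^2dt=(S+o(1))L,
\]
since the cross terms are $O(\log L)$. The Cauchy--Schwarz inequality gives $L\|G-FA\|^2\ge S+o(1)$, uniformly in $A$. It remains to let the finite set increase.
\end{proof}

\begin{thm}\label{t-main}
Let $F$ be an admissible Dirichlet series. Then for every Dirichlet polynomial $G$,
\[
\lim_{N\to\infty}(\log N)\,\dist^2(G,F\cdot\Pol_N)=\sideset{}{^*}\sum_\rho\frac{m(\rho)^2|G(\rho)|^2}{|\rho|^2}.
\]
In particular, $d_N(F)^2\log N\to\Sigma_F(1)$.
\end{thm}

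\begin{proof}
The lower bound is Lemma \ref{l-lower}, since $\|F\|<\infty$ by Lemma \ref{l-standard}(iv). For the upper bound we may assume that $|G|\le1$ on the critical line. Proposition \ref{p-construction} and (H4), with $\varphi=|G|^2$, give
\[
\limsup_{N\to\infty}(\log N)\dist^2(G,F\cdot\Pol_N)\le\Sigma_F(|G|^2)+C_F\,\eps .
\]
Now let $\eps\to0$.
\end{proof}

We can now settle the question raised in the introduction.

\begin{thm}\label{t-zeta}
The Riemann hypothesis holds if and only if
\[
\lim_{N\to\infty}d_N^2\log N=\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}.
\]
Moreover, $d_N^2\log N\to2+\gamma_0-\log4\pi$ if and only if the Riemann hypothesis holds and all the nontrivial zeros of $\zeta$ are simple.
\end{thm}

\begin{proof}
Under RH, $\zeta$ is an admissible Dirichlet series, and Theorem \ref{t-main} applies. Conversely, either limit relation implies $d_N\to0$, which implies RH by the criterion recalled in the introduction.

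The classical identity $\sum_\rho1/(\rho(1-\rho))=2+\gamma_0-\log4\pi$ counts the nontrivial zeros with multiplicity. Under RH its left side is $\sum^*m(\rho)/|\rho|^2$. This equals $\sum^*m(\rho)^2/|\rho|^2$ exactly when every $m(\rho)$ is $1$.
\end{proof}

\section{Zeros off the critical line}\label{s-off}

The continuous version of the Nyman--Beurling distance is
\[
D(L)=\dist(1,\zeta\cdot\EE_L).
\]
By the Mellin transform, this is the distance in $L^2(0,\infty)$ from the indicator of $(0,1]$ to the span of the fractional parts $v\mapsto\{\theta/v\}$, $e^{-L}\le\theta\le1$. It was studied in \cite{BBLS00} and \cite{Bur02}. It decreases with $L$ whether or not RH is true, which suggests the following question.

\begin{prob}
Without any hypothesis on the zeros of $\zeta$, how fast does $D(L)$ approach its limit?
\end{prob}

The limit is governed by the Blaschke product of the zeros to the right of the line (compare \cite{BSY99} and \cite{Bur01}):
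\[
B(s)=\prod_{\beta>1/2,\ \gamma>0}\frac{(s-\rho)(s-\bar\rho)}{(s-1+\bar\rho)(s-1+\rho)} .
\]
Here the zeros are repeated according to multiplicity, and $B=1$ under RH. The function $B$ is meromorphic in the plane and real on the real axis. Its modulus is at most $1$ for $x\ge0$ and at least $1$ for $x\le0$.

\begin{thm}\label{t-unconditional}
Unconditionally, as $L\to\infty$,
\[
D(L)^2=1-B(1)^2-B'(1)^2+\frac1L\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}\Big|B'(1)+B(1)\Big(1-\frac1\rho\Big)\Big|^2+o\Big(\frac1L\Big).
\]
\end{thm}

\begin{proof}
Put
\[
F(s)=\frac{(s-1)\zeta(s)}{sB(s)},\qquad G(s)=B'(1)+B(1)\Big(1-\frac1s\Big).
\]
The formula
\[
\frac{(s-1)\zeta(s)}{s^2}=\frac1s-\frac{s-1}s\int_1^\infty\{v\}v^{-s-1}dv
\]
shows that its left side belongs to $H^2\cap H^\infty$ of the half-plane $x>0$. Division by the Blaschke product preserves these classes, so $F/s$ belongs to them too. In particular, $\|F\|<\infty$. Since $|F|\le|(s-1)\zeta/s|$ for $x\le0$, with the reverse inequality for $x\ge0$, the function $F$ is admissible. On the critical line it has the same zeros as $\zeta$, with the same multiplicities.

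We pass to the variable $\omega=1-1/s$. For $A\in\EE_L$, the function $FA$ belongs to $H^2$ of the disk. Also $\zeta=FB/\omega$ and $B=B(1)+B'(1)\omega+\cdots$. The orthogonal projection of the unimodular function $\omega\overline B$ onto $H^2$ is therefore $G$. Hence
\[
\|1-\zeta A\|^2=\|\omega\overline B-FA\|^2=1-B(1)^2-B'(1)^2+\|G-FA\|^2 .
\]
It remains to prove that $L\dist^2(G,F\cdot\EE_L)\to\Sigma_F(|G|^2)$. The lower bound is Lemma \ref{l-lower}.

For the upper bound, fix $\eps$, take $H$ from the Vanishing Lemma, and define $\Psi$, $R$ and $g$ as in the proof of Proposition \ref{p-construction}, but with $M=0$. The estimate \eqref{gright} holds as before.

For $u\le0$, split $R=\Psi G(H-1)/F+\Psi G/F$ on $x=a$. By (H2) and Lemma \ref{l-standard}(iii), the first term contributes $O(L^Ce^{-c\sqrt L}e^{au})$ to $g(u)$. For the second term, move the line of integration to $x=L^4$. There $G/F$ is bounded and $|\Psi|=\exp(1-L^2-t^2/L^8)$, so the contribution is $O(L^4e^{-L^2}e^{L^4u})$.

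It follows that $A(s)=\int_0^Lg(u)e^{-uz}du$, which belongs to $\EE_L$, satisfies $R-A\ll1/L$ on the critical line. Finally,
\[
G-FA=G(1-H)+(1-\Psi)GH+F(R-A).
\]
The last two terms have norm $o(L^{-1/2})$, by the computation in \eqref{cutoff} and because $\|F\|<\infty$. Apply (H4), with $\varphi$ a multiple of $|G|^2$, and let $\eps\to0$.
\end{proof}

Since $B(1)>0$, the function $G$ has at most one zero, while $\zeta$ has infinitely many zeros on the critical line by Hardy's theorem. So the coefficient of $1/L$ in Theorem \ref{t-unconditional} is always positive.

\section{Asymptotic distribution of the error}\label{s-error}

The polynomials of Section \ref{s-construction} are not exactly optimal. They are close enough, however, to show that the error of the optimal approximants concentrates at the zeros of $F$.

\begin{prop}
Let $F$ be an admissible Dirichlet series, and let $A_N$ be the optimal approximant of length $N$ to $1/F$. Then for every bounded continuous $\varphi$,
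\[
\lim_{N\to\infty}(\log N)\int\varphi\,|1-FA_N|^2\,d\nu=\sideset{}{^*}\sum_\rho\frac{m(\rho)^2}{|\rho|^2}\,\varphi(\gamma).
\]
\end{prop}

\begin{proof}
We may assume that $0\le\varphi\le1$. Let $A$ be given by Proposition \ref{p-construction} with $G=1$. The function $1-FA_N$ is orthogonal to $F\cdot\Pol_N$. So (H4) and Theorem \ref{t-main} give
\[
L\|F(A-A_N)\|^2=L\|1-FA\|^2-L\,d_N(F)^2\le C_F\,\eps+o(1).
\]
Thus $L\|(1-FA_N)-(1-H)\|^2\le C_F\,\eps+o(1)$. The result follows from (H4) on letting $\eps\to0$.
\end{proof}

Several questions remain open. For $F=\zeta$ and $G=1$, our polynomials have the coefficients $\mu(n)$ for $n\le(\log N)^{80}$, but their later coefficients are defined in terms of the zeros. We do not know whether RH and the simplicity of the zeros are enough to make the explicit polynomials \eqref{VN} asymptotically optimal.

Our proof gives no rate of convergence in Theorem \ref{t-zeta}, because the functions $q_\rho$ depend on the gaps between the low zeros. It would be useful to know which spacing hypothesis yields a second term in \eqref{conj}.

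Finally, Theorem \ref{t-main} corresponds to the case $\alpha=0$ of the rates in \cite{BCLSS15}, with $\log N$ in place of the degree. If a Sobolev norm of order $\alpha/2$ is used on the critical line, one expects the rate $(\log N)^{\alpha-1}$ for $\alpha<1$, and $1/\log\log N$ for $\alpha=1$.

\end{document}
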